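\documentclass[11pt,letterpaper]{amsart}
\usepackage{mathtools,amssymb,amsthm,enumerate}
\usepackage[marginratio=1:1]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Num}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\slope}{\hat\mu}
\newcommand{\hcrit}{\hat h_{\mathrm{crit}}}
\newcommand{\gsum}{\sideset{}{^*}\sum}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
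\let\le\leqslant \let\ge\geqslant

\title{Counting algebraic points by degree and canonical height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an endomorphism of $\P^1$ of degree at least $2$ over a number field of degree $n$. We count the algebraic points $x$ of degree at most $D$ with $\widehat H_f(x)^{\deg x}\le X$, uniformly in $X$ as $D\to\infty$. There is an exponent $\lambda_f\ge1/4$, governed by the Lyapunov exponents of $f$, such that the count is $e^{o(D)}$ for $X\le D^{\lambda_f-\varepsilon}$ and $(X/D^{\lambda_f})^{(1+o(1))nD}$ for $X\ge D^{\lambda_f+\varepsilon}$. In particular, every rational map satisfies the dynamical Lehmer inequality, with a logarithm to spare, outside a set of subexponential growth.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation}
Let $f:\P^1\to\P^1$ have degree $d\ge2$ and be defined over a number field $K$ with $[K:\Q]=n$. Let $\hat h_f=\log\widehat H_f$ be its canonical height \cite{CS}, and write $\deg x=[K(x):K]$. By Northcott's theorem,
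\[
\Num_f(D,X):=\#\{x\in\P^1(\overline K):\deg x\le D,\ \widehat H_f(x)^{\deg x}\le X\}
\]
is finite. This function records the joint distribution of degree and canonical height.

For fixed $D$ its growth is understood. Olechnowicz \cite[Section 2.2]{Ol} extended the main term of Schanuel's theorem to the canonical height of any endomorphism of projective space. Applied to the symmetric powers of $f$, his theorem counts the effective divisors of any one degree as $X\to\infty$. For the Weil height, points of fixed degree had been counted by Masser and Vaaler \cite{MV}.

The principal open problem lies at the other extreme, where $X$ is small and $D$ is large. The dynamical Lehmer conjecture \cite[Conjecture 3.25]{Sil} says that for some $X>1$, and all $D$, only preperiodic points are counted. Lower bounds polynomial in the degree are known for special maps; see \cite{HS,Mello} for recent work. For general $f$, Baker \cite{Baker} showed that a single field of degree $D$ contains $O(D\log D)$ points with $\hat h_f\le c/D$, but $\Num_f$ involves all such fields at once. Comparing $\widehat H_f$ with the Weil height changes $X$ by a factor $e^{O(D)}$, and gives only $\log\Num_f(D,X)\ll D^2$ for bounded $X$.

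More is known for $f(z)=z^2$ over $\Q$, where $\widehat H_f(x)^{\deg x}$ is the Mahler measure. Dubickas and Konyagin \cite{DK} proved the upper bound $X^{(1+o(1))D}$ for $X\ge2$. Chern and Vaaler \cite{CV} computed the volume of the relevant star body, which is $(X/\sqrt D)^{D+1}e^{O(D)}$. Dubickas \cite{Dub} proved that subexponentially many polynomials have measure equal to a given integer below $D^{1/2-\varepsilon}$. All three rely on the geometry of the unit circle.

\begin{question}\label{q:main}
For an arbitrary map $f$, how large is $\Num_f(D,X)$ as $D\to\infty$?
\end{question}

We answer this on the logarithmic scale, for every $f$ and $K$.

\subsection*{Notation}
For each place $v$ of $K$, let $|\cdot|_v$ extend a standard absolute value of $\Q$, let $n_v$ be the local degree, and let $\C_v$ be the completed algebraic closure of $K_v$. We abbreviate $\frac1n\sum_v n_va_v$ to $\sum_v^*a_v$, and $\max\{a,0\}$ to $a^+$. On $\C_v^2$ we use the Euclidean norm if $v\mid\infty$ and the maximum norm otherwise. Fix a homogeneous lift $F$ of $f$ over $K$, and put
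\[
G_v(Z):=\lim_{k\to\infty}d^{-k}\log|F^k(Z)|_v,
\qquad
\kappa_v:=\frac{\log|{\Res F}|_v}{d(d-1)}.
\]
Note that $\sum_v^*\kappa_v=0$. We write $G_v(z)$ for $G_v(z,1)$. Implied constants may depend on $K$ and $F$.

Let $\mu_v$ be the equilibrium measure of $f$, on the Riemann sphere or on the Berkovich line over $\C_v$. With $\|f'\|$ the spherical derivative, the \emph{Lyapunov exponent} at $v$ and the \emph{critical height} are
\[
L_v:=\int\log\|f'\|\,d\mu_v,
\qquad
\hcrit(f):=\sum_c\hat h_f(c),
\]
where $c$ runs over the $2d-2$ critical points, with multiplicity.

Let $V_D$ be the space of binary forms of degree $D$ over $K$, identified with the polynomials in $z$ of degree at most $D$. For such a form, and a point $z$ with lift $Z$, put
\[
\|P\|(z):=|P(Z)|_v\,e^{-DG_v(Z)},
\qquad
\|P\|_{\sup}:=\sup_{z\in\P^1(\C_v)}\|P\|(z).
\]
A Hermitian or ultrametric norm on a space over $K_v$ induces norms on exterior powers, by the rule $\|e_1\wedge\dots\wedge e_r\|=\prod\|e_i\|$ for orthogonal $e_i$. For $v\nmid\infty$ we apply this to $V_{M-1}\otimes K_v$ and set
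\[
\Theta_v(M):=\log\|1\wedge z\wedge\dots\wedge z^{M-1}\|_{\sup}+\binom M2\kappa_v .
\]
This measures the smallness of the unit ball of the supremum norm, and does not depend on $F$. Finally, let
\begin{equation}\label{eq:lambda}
\lambda_v:=
\begin{dcases}
\frac{L_v}{2\log d} & v\mid\infty,\\
\lim_{k\to\infty}\frac{\Theta_v(d^k)}{d^k\log d^k} & v\nmid\infty,
\end{dcases}
\qquad\text{and}\qquad
\lambda_f:=\gsum_v\lambda_v .
\end{equation}
By Proposition \ref{prop:local}, the limits exist and almost all of them vanish.

\subsection*{Main result}

\begin{thm}\label{thm:main}
Let $f:\P^1\to\P^1$ be a morphism of degree $d\ge2$ over a number field $K$ of degree $n$, and let $\varepsilon>0$. As $D\to\infty$:
\begin{enumerate}[(i)]
\item uniformly for $1\le X\le D^{\lambda_f-\varepsilon}$,
\[\log\Num_f(D,X)=o(D);\]
\item uniformly for $X\ge D^{\lambda_f+\varepsilon}$,
\[\log\Num_f(D,X)\sim nD\log\big(X/D^{\lambda_f}\big).\]
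\end{enumerate}
The exponent $\lambda_f$ depends only on the $\overline K$-conjugacy class of $f$, and
\begin{equation}\label{eq:bounds}
\max\Big\{\frac14,\ \frac{\hcrit(f)}{2\log d}\Big\}\le\lambda_f\le\frac{\hcrit(f)+\log d!}{2\log d}.
\end{equation}
If $f$ has potentially good reduction at the primes dividing $d!$, then
\begin{equation}\label{eq:formula}
\lambda_f=\frac1{2\log d}\gsum_v L_v^+ .
\end{equation}
\end{thm}

\subsection*{Remarks}

\begin{rmk}
The count jumps from subexponential to superexponential as $X$ crosses $D^{\lambda_f}$. The theorem does not describe the transition window $X=D^{\lambda_f+o(1)}$ more finely.
\end{rmk}

\begin{rmk}
Nothing is assumed about the dynamics. The Julia set may be the whole sphere, critical points may be recurrent, and bad reduction may be wild. At a bad place dividing $d!$, we do not know whether $\lambda_v$ always equals $L_v^+/(2\log d)$.
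\end{rmk}

\begin{rmk}
Part (i) bounds the number of exceptions to the dynamical Lehmer inequality. It does not show that there are none, and the conjecture remains open.
\end{rmk}

\subsection*{Sketch}
We count points through their minimal polynomials. Those of measure at most $X$ are lattice points in an adelic star body, whose volume should be about $(X/D^{\lambda_f})^{nD}$. The Lyapunov exponents enter when we interpolate on a fibre of $f^k$, because the discriminant of that fibre is a product of derivatives of $f^k$. Minkowski's theorem then gives the lower bound.

The upper bound meets two obstacles. The first is that the star body is not convex. We cover it by few adelic ellipsoids, using the fact that the roots of a polynomial of small height have small energy.

The second is more serious. Volume does not bound the number of lattice points in an ellipsoid, since a sublattice might be much denser than the whole lattice. To rule this out, we regard polynomials as elements of the top field of the tower
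\[
K(z)\supset K(f(z))\supset K(f^2(z))\supset\dots,
\]
which we follow for about $\log D$ steps. Over itself, $K(z)$ has no proper nonzero subspaces, so it is semistable. Each step down the tower admits more subspaces, and refines the Harder--Narasimhan filtration. The refinement preserves the average slope and moves each slope only slightly. The slopes therefore form a martingale with small increments, and nearly all of them end within $o(\log D)$ of the mean. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS} converts this into a count.

The energy estimate is that of Favre and Rivera-Letelier \cite{FRL}. The adelic structure we put on $K(t)$ is Moriwaki's \cite{Mor}, and slopes over such fields are developed by Chen and Moriwaki \cite{CM}. Treating slopes as random variables goes back to Faltings--W\"ustholz \cite{FW} and Chen \cite{Chen}. The martingale along the dynamical tower appears to be new.

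\subsection*{Plan}
Section \ref{sec:app} gives consequences and examples. Section \ref{sec:green} collects the potential theory. Sections \ref{sec:nonarch} and \ref{sec:arch} estimate local determinants. Section \ref{sec:weights} constructs the covering, and Section \ref{sec:slopes} proves that slopes concentrate. Section \ref{sec:gn} contains the lattice point bound, and Section \ref{sec:proof} assembles the proof.

\section{Applications}\label{sec:app}

\subsection{The dynamical Lehmer problem}

\begin{cor}\label{cor:lehmer}
For every $\varepsilon>0$, all but $e^{o(D)}$ of the points $x$ of degree $D$ satisfy
\[
\hat h_f(x)\ge(\lambda_f-\varepsilon)\frac{\log D}{D}.
\]
This is false with $\lambda_f+\varepsilon$ in place of $\lambda_f-\varepsilon$.
\end{cor}

\begin{proof}
The first claim is Theorem \ref{thm:main}(i). For the second, take $X=D^{\lambda_f+\varepsilon/2}$. By part (ii), applied to $\lfloor D/\log^2D\rfloor$, degrees up to $D/\log^2D$ contribute $e^{o(D)}$ points to $\Num_f(D,X)$. If the stronger inequality held, so would the remaining degrees. This contradicts part (ii) applied to $D$.
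\end{proof}

Let $h_{\mathcal M}$ be an ample height on the moduli space of maps of degree $d$. Ingram \cite{Ingram} proved that $\hcrit\ge c_1h_{\mathcal M}-c_2$ away from the Latt\`es maps, with $c_1>0$ and $c_2$ independent of the map. Together with \eqref{eq:bounds}, this gives a statistical form of the dynamical Lehmer and Lang conjectures at once.

\begin{cor}
There is $c>0$, depending only on $d$ and $h_{\mathcal M}$, such that for each non-Latt\`es map $f$, all but $e^{o(D)}$ of the points of degree $D$ satisfy
\[
\hat h_f(x)\ge c\,\max\{1,h_{\mathcal M}(f)\}\,\frac{\log D}{D}.
\]
The rate implicit in $o(D)$ may depend on $f$ and $K$.
\end{cor}

\subsection{Some exponents}

\begin{eg}
A monic polynomial with coefficients in $\mathbf Z$ has good reduction everywhere, and $L_\infty=\log d+\sum_{f'(c)=0}G_\infty(c)$ for its standard lift. Hence
\[
\lambda_f=\frac12+\frac1{2\log d}\sum_{f'(c)=0}G_\infty(c).
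\]
This equals $1/2$ exactly when the Julia set is connected, in agreement with \cite{CV} for $z^2$. For $z^2+1$ it equals $0.6469\ldots$.
\end{eg}

\begin{eg}
The map $(z^2-1)/2z$ is conjugate to $z^2$ over $\Q(i)$. The two have different Schanuel constants over $\Q$ by \cite{Ol}, but both have exponent $1/2$.
\end{eg}

\begin{eg}
Let $f$ be the Latt\`es map induced by doubling on an elliptic curve with integral $j$-invariant. It has potentially good reduction everywhere, and $L_v=\frac12\log d$ for $v\mid\infty$. So $\lambda_f=1/4$, the least possible value. By Zdunik's theorem \cite{Zdunik}, every non-Latt\`es map has $L_v>\frac12\log d$ for $v\mid\infty$, and hence $\lambda_f>1/4$.
\end{eg}

\section{Green's functions}\label{sec:green}

\subsection{The kernel}
Let $S$ be a finite set of places, containing the archimedean ones, outside which $F$ has integral coefficients and unit resultant. We often omit the subscript $v$. Let $[z,x]$ be the chordal distance, extended to the Berkovich line as the spherical kernel, and put
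\[
g(z):=G(Z)-\log|Z|-\tfrac12\kappa_v,
\qquad
\gamma(z,x):=\log[z,x]-g(z)-g(x).
\]
Thus $-\gamma$ is the Arakelov--Green function of $f$. We use the following standard facts; see \cite[Chapter 10]{BR} and \cite{FRL}.
\begin{enumerate}
\item[(G1)] The function $g$ is continuous, and H\"older continuous on $\P^1(\C_v)$. In particular $\gamma$ is bounded above. For $v\notin S$ we have $g=0$, and $\mu_v$ is the Dirac mass at the Gauss point.
\item[(G2)] We have $\int\gamma(z,x)\,d\mu_v(z)=0$ and, counting multiplicities,
\[\sum_{y\in f^{-1}(w)}\gamma(y,x)=\gamma(w,f(x)).\]
\item[(G3)] The form $\langle\sigma,\sigma'\rangle:=-\iint\gamma\,d\sigma\,d\sigma'$ is positive semidefinite on signed measures of mass zero with continuous potentials. If $v\mid\infty$ and $\phi=\int\gamma(\cdot,x)\,d\sigma(x)$, then $\int|\nabla\phi|^2=2\pi\langle\sigma,\sigma\rangle$.
\end{enumerate}

For a nonzero form $P$ with roots $x_1,\dots,x_D$, put $m_v(P):=\int\log\|P\|\,d\mu_v$. Writing $P=\prod_i(Z\wedge Z_i)$, we get $m_v(P)=\sum_iG(Z_i)-D\kappa_v$ and
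\begin{equation}\label{eq:jensen}
\log\|P\|=m_v(P)+\sum_i\gamma(\cdot,x_i).
\end{equation}
If $P$ is defined over $K$, then
\[
m(P):=\gsum_v m_v(P)=\sum_i\hat h_f(x_i)\ge0 .
\]
We call this the \emph{height} of $P$, or of its divisor.

For forms $P_1,\dots,P_M$ of degree $M-1$, let $\det(P_i)$ be their determinant in the monomial basis. If $y_1,\dots,y_M$ have lifts $Y_j$, then Vandermonde's identity reads
\begin{equation}\label{eq:vand}
\log|{\det(P_i(Y_j))}|-(M-1)\sum_jG(Y_j)
=\log|{\det(P_i)}|+\sum_{i<j}\gamma(y_i,y_j)-\binom M2\kappa_v .
\end{equation}

Let $J$ be the Jacobian determinant of $F$ divided by $d$. Since $\|f'\|=|J(Z)||Z|^2/|F(Z)|^2$, we have $\log\|f'\|=\log\|J\|+2g\circ f-2g$. Integration gives $L_v=m_v(J)$, which is DeMarco's formula \cite{DeMarco}. Therefore
\begin{equation}\label{eq:lyap}
\log\|f'\|=L_v+\sum_c\gamma(\cdot,c)+2g\circ f-2g,
\qquad
\gsum_vL_v=\hcrit(f).
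\end{equation}

\subsection{Fibres}\label{sec:fibres}
Let $k\ge2$, $M=d^k$ and $F^k=(A,B)$. Fix, independently of $k$, a finite Galois-stable set $\Sigma$ of at least two points with $f(\Sigma)\subseteq\Sigma$. As $f^k$ has $O(k)$ critical values, there is an integer $q$ with $0\le q\ll k$ such that, at every archimedean place, the disc $|w-q|<4$ contains neither a critical value of $f^k$ nor a point of $\Sigma$. Put
\[
u:=f^k(z)-q\in K(z).
\]

For $v\mid\infty$, let $\psi_1,\dots,\psi_M$ be the inverse branches of $u$ on the disc $|u|<4$. They are univalent, have disjoint images, and omit $\Sigma$. Let $\sigma_a$ be the image under $\psi_a$ of the uniform probability measure on $|u|=1$.

For $v\nmid\infty$, let $\Omega_v$ be a complete algebraically closed extension of $\C_v$ containing an element $u_0$ such that $|\sum a_iu_0^i|=\max|a_i|$ for all $a_i\in\C_v$. The formulas above remain valid over $\Omega_v$. The fibre $f^{-k}(q+u_0)$ consists of $M$ distinct points of $\Omega_v\setminus\C_v$. They induce points $\xi_1,\dots,\xi_M$ of the Berkovich line over $\C_v$, namely the preimages of the Gauss point listed with multiplicity. Let $\sigma_a$ be the Dirac mass at $\xi_a$.

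In both cases put $\nu_v:=\frac1M\sum_a\sigma_a$ and $\nu_v^0:=f^k_*\sigma_a$. So $\nu_v^0$ is uniform on $|w-q|=1$, or is the Dirac mass at the Gauss point. By (G2), for $0\le i\le k$,
\begin{equation}\label{eq:push}
\int\gamma(f^i(z),x)\,d\nu_v(z)=d^{\,i-k}\int\gamma(w,f^{k-i}(x))\,d\nu_v^0(w).
\end{equation}

\begin{lem}\label{lem:disc}
Let $w\in\C$ with $|w-q|\le1$ if $v\mid\infty$, and let $w=q+u_0$ otherwise. For $y\in f^{-k}(w)$ put $\Delta(y):=\sum_{y'}\gamma(y,y')$, summed over the other points of the fibre. Then
\[
\Delta(y)=\log\|(f^k)'\|(y)+O(1)
\qquad\text{and}\qquad
\frac1M\sum_y\Delta(y)=kL_v+O(\log k).
\]
\end{lem}

\begin{proof}
By (G2), $\Delta(y)$ is the limit of $\gamma(w,f^k(z))-\gamma(y,z)$ as $z\to y$. This limit is $\log\|(f^k)'\|(y)-2g(w)+2g(y)$, which by \eqref{eq:lyap} equals $kL_v+\sum_{i<k}\sum_c\gamma(f^i(y),c)$. Averaging with (G2) gives
\[
\frac1M\sum_y\Delta(y)=kL_v+\sum_{j=1}^kd^{-j}\sum_c\gamma(w,f^j(c)).
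\]
Finally $[w,f^j(c)]\gg k^{-2}$ if $v\mid\infty$, and $[w,f^j(c)]=1$ otherwise.
\end{proof}

\section{Nonarchimedean computations}\label{sec:nonarch}

Fix $v\nmid\infty$. The first lemma says that a generic fibre sees the supremum norm.

\begin{lem}\label{lem:division}
Let $s=\sum_iP_i(z)u^i$, a finite sum with $P_i\in V_{M-1}\otimes K_v$. Then
\[
\max_{y\in f^{-k}(q+u_0)}|s(y)|\,e^{-(M-1)G(y)}\asymp\max_i\|P_i\|_{\sup},
\]
with constants independent of $k$ and $s$.
\end{lem}

\begin{proof}
The left side is clearly at most the right. For the converse, put $R=A-(q+u_0)B$ and $Q=\sum_iu_0^iP_i$. Then $\deg Q<M=\deg R$, and $Q=s$ at the roots $y$ of $R$. So for $x\in\C_v$,
\begin{equation}\label{eq:lagrange}
\frac{Q(x)}{R(x)}=\sum_y\frac{s(y)}{(x-y)R'(y)}.
\end{equation}
Let $r=r(y)>0$ be the distance from $y$ to $\C_v$. The open discs $|z-y|<r(y)$ are equal or disjoint, and every rational function over $\C_v$ has constant absolute value on each of them. The terms of \eqref{eq:lagrange} belonging to one disc add up to the total residue of $s(z)/((x-z)R(z))$ in that disc. By Cauchy's estimate on circles of radius tending to $r$, this has absolute value at most
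\[
\frac{r\,|s(y)|}{|x-y|\,|R|_{y,r}},
\]
where $|\cdot|_{y,r}$ is the supremum on the closed disc of radius $r$ about $y$.

For $r'>r$, the disc of radius $r'$ about $y$ has a centre in $\C_v$. Expanding about that centre gives $|R|_{y,r'}=\max\{|A|_{y,r'},|B|_{y,r'}\}$. Hence $|R|_{y,r}\ge|F^k(y,1)|$. Similarly $|R(x)|=|F^k(x,1)|$ and $|Q(x)|=\max_i|P_i(x)|$. Since
\[
|F^k(z,1)|\asymp e^{MG(z)}\asymp e^{(M-1)G(z)}\max\{1,|z|\},
\]
we obtain
\[
\max_i\|P_i\|(x)\ll\max_y\ \frac{r(y)\max\{1,|x|\}}{|x-y|\max\{1,|y|\}}\ |s(y)|\,e^{-(M-1)G(y)}.
\]
The fraction is at most $1$. Indeed, if $|x|\le\max\{1,|y|\}$ we use $r(y)\le|x-y|$; otherwise $|x-y|=|x|$ and we use $r(y)\le|y|$.
\end{proof}

\begin{propn}\label{prop:local}
The limit $\lambda_v$ in \eqref{eq:lambda} exists. It is unchanged by finite extension of $K_v$ and by conjugation of $f$, and it vanishes if $f$ has potentially good reduction at $v$. Moreover,
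\begin{equation}\label{eq:sandwich}
L_v^+\le2\lambda_v\log d\le L_v-\log|d!|_v .
\end{equation}
\end{propn}

\begin{proof}
By Hadamard's inequality, $\|1\wedge\dots\wedge z^{M-1}\|_{\sup}$ is the minimum of $\prod\|P_i\|_{\sup}/|{\det(P_i)}|$ over bases defined over $K_v$. So \eqref{eq:vand} gives
\[
\Theta_v(M)\ge\sum_{i<j}\gamma(y_i,y_j)
\]
for any points $y_j$. By (G2) and continuity, we can choose them successively with $\sum_{i<j}\gamma(y_i,y_j)\ge-1$ for each $j$. Thus $\Theta_v(M)\ge-M$. Taking instead the fibre of Lemma \ref{lem:disc} gives $\Theta_v(M)\ge\frac12M(kL_v+O(\log k))$. These two bounds yield the left half of \eqref{eq:sandwich}, once the limit exists.

For existence, consider
\begin{equation}\label{eq:mult}
V_{M-1}\otimes V_{r-1}\longrightarrow V_{rM-1},\qquad P\otimes Q\longmapsto P\cdot Q(A,B).
\end{equation}
Over any field this is an isomorphism when $A$ and $B$ are coprime: a relation $\sum_iP_iA^iB^{r-1-i}=0$ forces $A\mid P_0$, hence $P_0=0$, and so on. Its determinant has degree $Mr(r-1)$ in the coefficients of $(A,B)$, so it is $\pm\Res(A,B)^{r(r-1)/2}$. Also $\log|{\Res(A,B)}|=M(M-1)\kappa_v$, because $f$ and $f^k$ have the same kernel $\gamma$. Since $\|Q(A,B)\|=\|Q\|\circ f^k$ and
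\[
r\binom M2+M\binom r2+\binom r2M(M-1)=\binom{rM}2,
\]
multiplying orthogonal bases gives $\Theta_v(rM)\le r\Theta_v(M)+M\Theta_v(r)$. So $\Theta_v(d^k)/d^k$ is subadditive in $k$, and the limit exists.

A finite extension of $K_v$ can only decrease $\Theta_v(M)$. Conversely, expand forms defined over the extension in a fixed $K_v$-basis of it. The components are traces, so their norms exceed the original ones by at most a constant factor. By multilinearity of the determinant, the decrease is $O(M)$. Conjugating $F$ by $\mathrm{SL}_2$ does not change $\Theta_v$. At a place of good reduction, the monomials are orthonormal for a suitable lift, and $\Theta_v=0$.

It remains to prove the right half of \eqref{eq:sandwich}. Let $E$ be the completion of $K(u)$ for the Gauss norm. Then $K(z)\otimes_{K(u)}E$ is a product of fields $E_\xi$, which we equip with the maximum of their absolute values. Since $K(z)/K(u)$ is a tower of $k$ extensions of degree $d$, each $[E_\xi:E]$ divides $(d!)^k$. Given $s\ne0$, choose $\xi$ where $|s|_\xi$ is largest, and let $s'$ equal $1/s$ in $E_\xi$ and $0$ elsewhere. Then $\|s'\|=1/\|s\|$ and $|{\Tr(ss')}|\ge|d!|_v^k$. So the map to the dual space defined by the trace form shrinks norms by a factor of at worst $|d!|_v^k$. Taking determinants,
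\[
|d!|_v^{kM}\,\|1\wedge\dots\wedge z^{M-1}\|^2\le|{\det(\Tr z^{i+j})}|=\prod_{y\ne y'}|y-y'|,
\]
where $y,y'$ run over $f^{-k}(q+u_0)$. Now scale the absolute value on each $E_\xi$ by $e^{-(M-1)G(\xi)}$. By Lemma \ref{lem:division}, the resulting norm is within a constant factor of the scalar extension of $\|\cdot\|_{\sup}$ to $E$. Hence
\[
2\Theta_v(M)\le\sum_y\Delta(y)-kM\log|d!|_v+O(M),
\]
and Lemma \ref{lem:disc} finishes the proof.
\end{proof}

\section{Archimedean computations}\label{sec:arch}

Fix $v\mid\infty$ and put $\|P\|_2^2:=\int\|P\|^2\,d\mu_v$. If $v$ is real, this Hermitian form has a real Gram matrix in the monomial basis, so its determinant may be computed over $\C$.

\begin{propn}\label{prop:arch}
For $M=d^k$,
\[
\log\|1\wedge\dots\wedge z^{M-1}\|_2+\binom M2\kappa_v\le\frac M2\big(kL_v-\log M\big)+O(M\log k).
\]
\end{propn}

\begin{proof}
Put $y_a=\psi_a(0)$, and let
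\[
\rho_a=\frac1{(1+q^2)\|(f^k)'\|(y_a)}\ge e^{-O(k)}
\]
be the spherical length of $\psi_a'(0)$. Rotate the sphere so that the point of $\Sigma$ farthest from $y_a$ lies at infinity. Then $\psi_a$ is holomorphic, $y_a$ is bounded, and $\psi_a$ omits another bounded point. Koebe's one-quarter and growth theorems show that $\rho_a\ll1$, that $[\psi_a(u),y_a]\gg\rho_a|u|$ for $|u|<1$, and that $\psi_a(\{|u|<1\})$ contains a disc $U_a$ about $y_a$ of radius $\asymp\rho_a$.

Let $Q_a$ be a complex form of degree $M-1$, vanishing at the $y_{a'}$ with $a'\ne a$, and scaled so that $m_v(Q_a)=\log\rho_a$. By \eqref{eq:jensen}, (G2) and the preceding estimates,
\[
\|Q_a\|(z)\asymp\rho_a\frac{[f^k(z),q]}{[z,y_a]}\ll\min\Big\{1,\frac{\rho_a}{[z,y_a]}\Big\}.
\]
The discs $U_a$ are disjoint. With $\rho=\min_a\rho_a$, integration against spherical area gives
\[
\sum_a\|Q_a\|^2(z)\ll\sum_a\int_{U_a}\frac{dx}{\rho^2+[z,x]^2}\ll k .
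\]
By Hadamard's inequality and the AM--GM inequality,
\[
\log\|Q_1\wedge\dots\wedge Q_M\|_2\le-\tfrac12M\log M+O(M\log k).
\]
On the other hand, $\log\|Q_a\|(y_a)=\log\rho_a+\Delta(y_a)=O(\log k)$ by Lemma \ref{lem:disc}. The evaluation matrix in \eqref{eq:vand} is diagonal, so
\[
\log|{\det(Q_a)}|=\binom M2\kappa_v-\frac12MkL_v+O(M\log k).
\]
Subtract the last display from the one before it.
\end{proof}

\section{Weights}\label{sec:weights}

From now on $D$ is large. Let $N$ be the least power of $d$ exceeding $D$, let $b$ be the largest power of $d$ not exceeding $\sqrt{\log D}$, and define $k$ by
\[
M=d^k=N/b .
\]
Thus $D/M\le b$ and $\log M\sim\log D$. We use the objects of Section \ref{sec:fibres} for this $k$.

\begin{defn}
A \emph{weight} is a family of real numbers $\alpha=(\alpha_{v,a})$, indexed by places $v$ and $1\le a\le M$, and vanishing for $v\notin S$. For $v\nmid\infty$ we require that $\alpha_{v,a}$ depend only on the absolute value which $\xi_a$ induces on $K(z)$. We view $\alpha$ as the function equal to $\alpha_{v,a}$ on the support of $\sigma_a$. Its \emph{mean} is $\bar\alpha:=\sum_v^*\int\alpha\,d\nu_v$.
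\end{defn}

\begin{propn}\label{prop:cover}
Let $T\ge0$ and $\cT:=T+\log D$. There is a set of at most $\exp O(M\log\cT)$ weights, each with $\bar\alpha\le O(\cT^{3/4})$, having the following property. For every squarefree $P\in V_D$ with $m(P)\le T$, some weight in the set satisfies
\begin{equation}\label{eq:dominate}
\log\|P\|\le m_v(P)+\alpha\quad\text{on the support of $\nu_v$, for every $v$.}
\end{equation}
\end{propn}

\begin{proof}
For $v\notin S$, \eqref{eq:dominate} holds because $\gamma\le0$. For $v\in S$, let $\delta_x'$ be the uniform probability measure on the circle of chordal radius $\eta$ about $x$; at a finite place, this means the Dirac mass at the corresponding Berkovich point. Take $\eta=D^{-C}$ with $C$ a large constant. By Jensen's formula and H\"older continuity of $g$,
\begin{equation}\label{eq:smooth}
\int\gamma(z,\cdot)\,d\delta'_x\ge\max\{\gamma(z,x)-O(1/D),\ -O(\log D)\}.
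\end{equation}
Let $x_1,\dots,x_D$ be the roots of $P$, and put
\[
\chi_v=\sum_i\delta'_{x_i}-D\mu_v,\qquad
\phi=\int\gamma(\cdot,x)\,d\chi_v(x),\qquad
\mathcal E_v=-\sum_{i\ne j}\gamma(x_i,x_j).
\]
By \eqref{eq:smooth},
\[
\log\|P\|\le m_v(P)+\phi+O(1),
\qquad
0\le\langle\chi_v,\chi_v\rangle\le\mathcal E_v+O(D\log D).
\]
The product formula for the discriminant gives $\sum_v^*\mathcal E_v=2(D-1)m(P)$, and $\mathcal E_v\ge0$ for $v\notin S$. Hence
\begin{equation}\label{eq:energy}
\langle\chi_v,\chi_v\rangle\ll D\cT\qquad(v\in S).
\end{equation}

Fix $v\in S$ and put $p_a=\int\phi\,d\sigma_a=-\langle\chi_v,\sigma_a-\mu_v\rangle$. By \eqref{eq:push} and (G1), the average of the $p_a$ is at most $O(b)$. Next, (G1) and (G2) give $\gamma(y,x)\ge\gamma(f(y),f(x))-O(1)$. Iterating,
\[
\langle\sigma_a-\mu_v,\sigma_a-\mu_v\rangle\le O(k)-\iint\gamma\,d\nu_v^0\,d\nu_v^0\ll k .
\]
By \eqref{eq:energy}, the vector $(p_a)\in\R^M$ therefore lies in a possibly degenerate ellipsoid, independent of $P$, whose semiaxes satisfy $\sum_js_j^2\ll D\cT Mk$. Every unit cube meeting it lies in the ellipsoid with semiaxes $(2s_j^2+2M)^{1/2}$. By the AM--GM inequality, the latter has volume at most $O(1+bk\cT)^{M/2}$. So there are at most $\exp O(M\log\cT)$ possibilities for the vector $(\lceil p_a\rceil)$.

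If $v\nmid\infty$, then $\phi(\xi_a)=p_a$, and we take $\alpha_{v,a}=\lceil p_a\rceil+C'$ for a suitable constant $C'$. This is allowed because $\phi$ is Galois invariant over $K_v$.

Suppose $v\mid\infty$, and let $e_a$ be the $L^2$ norm of $\nabla(\phi\circ\psi_a)$ on $|u|<2$. By (G3), conformal invariance and disjointness of the branches, $\sum_ae_a^2\ll D\cT$. The $e_a$ thus have average $O(\sqrt{b\cT})$, and there are at most $\exp O(M\log\cT)$ possibilities for $(\lceil e_a\rceil)$.

Choose a holomorphic lift $Z(u)$ of $\psi_a(u)$ with $F^k(Z(u))=(q+u,1)$. As $\phi+DG$ is plurisubharmonic in $Z$, the function
\[
\phi(\psi_a(u))+\frac DM\,G(q+u)
\]
is subharmonic. Its second term oscillates by $O(b)$ on $|u|<2$. So the value of $\phi\circ\psi_a$ at a point of the unit circle exceeds its mean over the unit disc about that point by at most $O(b)$. That mean is $p_a+O(e_a)$, by the Poincar\'e and trace inequalities. We may therefore take $\alpha_{v,a}=\lceil p_a\rceil+C'(\lceil e_a\rceil+b)$.

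The resulting weight has mean at most $O(b+\sqrt{b\cT})=O(\cT^{3/4})$.
\end{proof}

\section{Slopes}\label{sec:slopes}

In this section we assume that $K$ is totally imaginary and that $f(\infty)=\infty$. A weight $\alpha$ defines norms on $V_D$ by
\[
\|P\|_{v,\alpha}:=
\begin{dcases}
\Big(N\int\|P\|^2e^{-2\alpha}\,d\nu_v\Big)^{1/2} & v\mid\infty,\\
\max_a\ \|P\|(\xi_a)\,e^{-\alpha_{v,a}} & v\nmid\infty.
\end{dcases}
\]
For a subspace $W\subseteq V_D$ with basis $P_1,\dots,P_r$, put $\deg_\alpha W:=-\sum_v^*\log\|P_1\wedge\dots\wedge P_r\|_{v,\alpha}$.

\begin{thm}\label{thm:slopes}
As $D\to\infty$, uniformly in the weight $\alpha$ and the subspace $W\subseteq V_D$,
\[
\deg_\alpha W\le\big(\bar\alpha-(\lambda_f+o(1))\log D\big)\dim W+o(D).
\]
\end{thm}

\subsection{The tower}
Write $b=d^e$, and put
\[
x_i=f^i(z)\quad(0\le i<k),\qquad x_{k+j}=u^{d^j}\quad(0\le j\le e),\qquad\cL_i=K(x_i).
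\]
Then $[\cL_i:\cL_{i+1}]=d$. Let $t=u^b$, $\cL=\cL_0=K(z)$ and $\cK=\cL_{k+e}=K(t)$, so that $[\cL:\cK]=N$. The elements
\begin{equation}\label{eq:basis}
z^ju^l\qquad(0\le j<M,\quad0\le l<b)
\end{equation}
form a basis of $\cL$ over $\cK$. Let $\cO$ be their $K[t]$-span. Because $\infty$ is fixed, $A-(q+u)B$ has constant leading coefficient as a polynomial in $z$, so $\cO$ is the ring $K[z,u]$. A B\'ezout identity for $A$ and $B$ shows that $1/B\in\cO$. The finite poles of each $x_i$ are zeros of $B$, so all the $x_i$ lie in $\cO$.

We equip $\cK$ with a measure space of absolute values $\omega$, of three kinds.
\begin{enumerate}[(a)]
\item For $v\mid\infty$ and $\tau$ a transcendental point of the unit circle, take $\varphi\mapsto|\varphi(\tau)|_v$. These carry $n_v/n$ times the uniform probability measure in $\tau$.
\item For $v\nmid\infty$, take the Gauss norm, with mass $n_v/n$.
\item For each monic irreducible $p\in K[t]$, take $e^{-\operatorname{ord}_p}$. Its mass is the integral of $\log|p|_\omega$ over (a) and (b), which is nonnegative.
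\end{enumerate}
The product formula holds by construction.

Write $\cL\otimes\cK_\omega=\prod_{\xi\mid\omega}\cL_\xi$, and let $n_\xi$ be the local degrees. For a function $\beta$ of $\xi$, norm this space by
\[
\Big(\sum_\xi|s|_\xi^2e^{-2\beta(\xi)}\Big)^{1/2}\ \text{in case (a)},
\qquad
\max_\xi|s|_\xi e^{-\beta(\xi)}\ \text{in case (b)}.
\]
In case (c), declare \eqref{eq:basis} orthonormal. Unless stated otherwise,
\[
\beta=DG+\alpha .
\]
Averaging $\frac1N\sum_\xi n_\xi\delta_\xi$ over the $\omega$ above $v$ gives $\nu_v$, where at finite places we identify Galois conjugate points.

For a $\cK$-subspace $W\subseteq\cL$ with basis $s_1,\dots,s_r$, and for $W'\subsetneq W$, put
\[
\deg W:=-\int\log\|s_1\wedge\dots\wedge s_r\|_\omega\,d\omega,
\qquad
\slope(W/W'):=\frac{\deg W-\deg W'}{\dim W-\dim W'}.
\]
Here and below, dimensions of subspaces of $\cL$ are taken over $\cK$.

Above $v\notin S$, the basis \eqref{eq:basis} is orthonormal, since it reduces to a basis of the residue field extension. Above $S$, our norms are within a bounded factor, for fixed $D$ and $\alpha$, of those making it orthonormal. For the latter norms all degrees are at most $0$, by the product formula. So degrees are finite and bounded above. The local Hadamard inequalities give
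\begin{equation}\label{eq:supermod}
\deg(W+U)+\deg(W\cap U)\ge\deg W+\deg U .
\end{equation}

\begin{lem}\label{lem:mean}
We have $\slope(\cL)\le\bar\alpha-(\lambda_f+o(1))\log D$, uniformly in $\alpha$.
\end{lem}

\begin{proof}
First take $\beta=(M-1)G$, and consider the logarithmic norm of the wedge of \eqref{eq:basis}. It vanishes except above $S$. Above a finite $v\in S$, Lemma \ref{lem:division} shows that the norm is within a constant factor of an orthogonal sum of $b$ copies of the scalar extension of $\|\cdot\|_{\sup}$. So we get
\[
b\Big(\Theta_v(M)-\binom M2\kappa_v\Big)+O(N).
\]
Above $v\mid\infty$, the determinant of the values of \eqref{eq:basis} has modulus $b^{N/2}$ times the product of the Vandermonde determinants of $b$ fibres of $u$. By \eqref{eq:vand} and Lemma \ref{lem:disc}, we get
\[
b\Big(\frac12MkL_v-\binom M2\kappa_v\Big)+O(N\log k).
\]
The slope of $\cL$ for this $\beta$ is therefore $-(\lambda_f+o(1))\log M$.

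Passing to $\beta=DG+\alpha$ adds $\bar\alpha+(D-M+1)\sum_v^*\int G\,d\nu_v$. Now
\[
G(z)=-\gamma(z,\infty)-G(1,0)+\kappa_v,
\qquad
\gsum_vG_v(1,0)=\hat h_f(\infty)=0 .
\]
By \eqref{eq:push}, $\int\gamma(z,\infty)\,d\nu_v=O(M^{-1}\log k)$, and this integral vanishes for $v\notin S$. So we have added $\bar\alpha+O(b\log k)=\bar\alpha+o(\log D)$.
\end{proof}

\subsection{One step}

\begin{lem}\label{lem:cost}
There is $H\ll\log k$, independent of $\alpha$ and $i$, such that for all $\cL_{i+1}$-subspaces $W'\subsetneq W$ of $\cL$,
\[
\slope(x_iW/x_iW')\ge\slope(W/W')-H .
\]
\end{lem}

\begin{proof}
We bound the norm, at each $\omega$, of the determinant of $x_i:W/W'\to x_iW/x_iW'$. In case (c) it is at most $1$, because $x_i\in\cO$.

In cases (a) and (b), all four subspaces split orthogonally over the absolute values $\zeta\mid\omega$ of $\cL_{i+1}$. The $\zeta$-part of $W/W'$ accounts for a proportion $n_\zeta/[\cL_{i+1}:\cK]$ of its dimension. On this part, $x_i$ has norm at most $\max_{\xi\mid\zeta}|x_i|_\xi$, with $\xi$ running over absolute values of $\cL_i$. As $n_\zeta\le n_\xi$, the logarithmic norm of the determinant, divided by $\dim(W/W')$, is at most
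\[
\frac d{[\cL_i:\cK]}\sum_{\xi\mid\omega}n_\xi\log^+|x_i|_\xi .
\]
Its integral is $d\sum_v^*\int\log^+|x_i|\,d\nu_v$. The terms with $v\notin S$ or $i\ge k$ vanish. The others are $O(\log k)$ by \eqref{eq:push}, since $\log^+|z|=-\gamma(z,\infty)+O(1)$.
\end{proof}

Call a quotient $U'/U$ of $\cL_i$-subspaces \emph{$i$-semistable} if $\slope(W/U)\le\slope(U'/U)$ for all $\cL_i$-subspaces $U\subsetneq W\subseteq U'$. Equivalently, its nonzero quotients over $\cL_i$ have slope at least $\slope(U'/U)$.

Every quotient of $\cL_i$-subspaces has a Harder--Narasimhan filtration over $\cL_i$, with $i$-semistable steps of decreasing slopes. The usual construction applies once the supremum of the slopes is attained. To see that it is, take the largest dimension in which the supremum is approached. By \eqref{eq:supermod}, two distinct near-maximizers of that dimension would sum to a near-maximizer of larger dimension. So all sufficiently good ones coincide.

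\begin{lem}\label{lem:step}
If $U'/U$ is $i$-semistable, then its Harder--Narasimhan slopes over $\cL_{i+1}$ lie within $dH$ of $\slope(U'/U)$.
\end{lem}

\begin{proof}
Write $x=x_i$, and let $\mu_+$ and $\mu_-$ be the largest and smallest of these slopes.

Let $W/U$ be the first step. Put $W_{-1}=U$ and $W_j=W+xW+\dots+x^jW$ for $0\le j<d$. If $W_j\ne W_{j-1}$, put $W'=W\cap x^{-j}W_{j-1}$, which contains $U$. By \eqref{eq:supermod}, Lemma \ref{lem:cost} and semistability of $W/U$,
\[
\slope(W_j/W_{j-1})\ge\slope(x^jW/x^jW')\ge\slope(W/W')-dH\ge\mu_+-dH .
\]
Since $W_{d-1}$ is an $\cL_i$-subspace of $U'$, we get $\slope(U'/U)\ge\slope(W_{d-1}/U)\ge\mu_+-dH$.

Now let $U'/W$ be the last step. Put $Y_{-1}=U'$ and $Y_j=W\cap x^{-1}W\cap\dots\cap x^{-j}W$. Then $x^jY_{j-1}\cap W=x^jY_j$. If $Y_j\ne Y_{j-1}$, the same three facts give
\[
\slope(Y_{j-1}/Y_j)-dH\le\slope(x^jY_{j-1}/x^jY_j)\le\slope\big((x^jY_{j-1}+W)/W\big)\le\mu_- .
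\]
Since $Y_{d-1}$ is an $\cL_i$-subspace containing $U$, we get $\slope(U'/U)\le\slope(U'/Y_{d-1})\le\mu_-+dH$.
\end{proof}

\subsection{The martingale}

\begin{proof}[Proof of Theorem \ref{thm:slopes}]
The filtration $0\subset\cL$ has a single step, which is trivially $0$-semistable. Given a filtration with $i$-semistable steps, refine each step by its Harder--Narasimhan filtration over $\cL_{i+1}$.

Choose a step of the final filtration at random, with probability proportional to its dimension. Let $\mathsf S_i$ be the slope of the step of the $i$th filtration containing it. Since degree and dimension are additive, $\mathsf S_0,\dots,\mathsf S_{k+e}$ is a martingale, with $\mathsf S_0=\slope(\cL)$. By Lemma \ref{lem:step}, its increments are $O(\log k)$. Azuma's inequality gives a constant $c>0$ such that
\[
\Pr(\mathsf S_{k+e}>\mathsf S_0+y)\le\exp\Big(-\frac{cy^2}{k\log^2k}\Big)\qquad(y\ge0).
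\]
With $\theta=\slope(\cL)+k^{2/3}$, it follows that $\mathbf E(\mathsf S_{k+e}-\theta)^+=o(1)$.

Let $(U_j)$ be the final filtration, and let $\mathcal W\subseteq\cL$ be any $\cK$-subspace. By \eqref{eq:supermod} and semistability, each nonzero $(\mathcal W\cap U_j)/(\mathcal W\cap U_{j-1})$ has slope and dimension at most those of $U_j/U_{j-1}$. Hence
\begin{equation}\label{eq:concentration}
\deg\mathcal W\le\theta\dim\mathcal W+N\,\mathbf E(\mathsf S_{k+e}-\theta)^+=\theta\dim\mathcal W+o(D).
\end{equation}

Finally, let $W\subseteq V_D$ be a $K$-subspace. Since $z$ has degree $N>D$ over $\cK$, the space $\mathcal W=W\otimes\cK$ embeds in $\cL$. We claim that $\deg_\alpha W\le\deg\mathcal W$, and check this on a basis of $W$. In case (a), the Gram matrix for $\|\cdot\|_{v,\alpha}$ is the average over $\tau$ of the Gram matrices for $\|\cdot\|_\omega$, and $\log\det$ is concave. In case (b), $\|\cdot\|_\omega$ restricts to $\|\cdot\|_{v,\alpha}$, and Hadamard's inequality applies. In case (c), the wedge has norm at most $1$ because $W\subseteq\cO$. The theorem now follows from \eqref{eq:concentration} and Lemma \ref{lem:mean}.
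\end{proof}

\section{Geometry of numbers}\label{sec:gn}

For a Euclidean lattice $\Lambda$, let $\det\Lambda$ be its covolume in its span, with $\det0=1$, and put $\vartheta_s(\Lambda)=\sum_{x\in\Lambda}e^{-\pi|x|^2/s^2}$.

\begin{thm}[Regev--Stephens-Davidowitz \cite{RS}]\label{thm:RS}
Let $\ell=10(\log r+2)$. If $\Lambda$ has rank at most $r$ and all its sublattices have determinant at least $1$, then $\vartheta_{1/\ell}(\Lambda)\le3/2$.
\end{thm}

We need the following standard consequence.

\begin{cor}\label{cor:count}
A lattice $\Lambda$ of rank $r$ has at most
\[
\frac94\,e^{\pi R^2/\ell^2}\max_{\Lambda'\subseteq\Lambda}\frac{\ell^{3\rk\Lambda'}}{\det\Lambda'}
\]
points of length at most $R$.
\end{cor}

\begin{proof}
Put $\Gamma=\ell^{-2}\Lambda$. The number of points is at most $e^{\pi R^2/\ell^2}\vartheta_{1/\ell}(\Gamma)$. Let $\Gamma_1\subseteq\Gamma$ be a sublattice of least determinant. By minimality, both $\Gamma/\Gamma_1$ and the dual $\Gamma_1^*$ satisfy the hypothesis of Theorem \ref{thm:RS}. By Poisson summation, a translate of $\Gamma_1$ has no more Gaussian mass than $\Gamma_1$, so $\vartheta_{1/\ell}(\Gamma)\le\vartheta_{1/\ell}(\Gamma_1)\vartheta_{1/\ell}(\Gamma/\Gamma_1)$. By Poisson summation again,
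\[
\vartheta_{1/\ell}(\Gamma_1)\le\vartheta_\ell(\Gamma_1)=\frac{\ell^{\rk\Gamma_1}}{\det\Gamma_1}\,\vartheta_{1/\ell}(\Gamma_1^*).
\]
Apply Theorem \ref{thm:RS} twice.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $T=\log X$, and let $I(D,T)$ be the number of irreducible effective divisors over $K$ of degree exactly $D$ and height at most $T$. Then
\[
\sum_{D'\le D}I(D',T)\le\Num_f(D,X)\le D\sum_{D'\le D}I(D',T).
\]

\smallskip\noindent\textit{Step 1---The exponent.}
Proposition \ref{prop:local} shows that $\lambda_f$ is invariant under conjugation and field extension, and gives \eqref{eq:formula}. Summing \eqref{eq:sandwich} and using \eqref{eq:lyap} gives the bounds in \eqref{eq:bounds} involving $\hcrit$. For $v\mid\infty$, Ruelle's inequality gives $L_v\ge\frac12\log d$. Since every $\lambda_v$ is nonnegative, $\lambda_f\ge1/4$.

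\smallskip\noindent\textit{Step 2---Divisors of one degree.}
We claim that for each $\delta>0$, all sufficiently large $D$, and all $T\ge0$,
\begin{equation}\label{eq:upper}
\log I(D,T)\le nD\big((1+\delta)T-(\lambda_f-\delta)\log D\big)^++\delta D .
\end{equation}
Choose a totally imaginary Galois extension $K'/\Q$ containing $K$ and a fixed point of $f$. Conjugate $F$ by an element of $\mathrm{SL}_2(K')$ taking this point to $\infty$. We apply Sections \ref{sec:weights} and \ref{sec:slopes} over $K'$. Let $V$ be the space of forms of degree $D$ over $K'$, and let $V^0\subseteq V$ be the $K$-structure coming from the original coordinates.

Each divisor counted by $I(D,T)$ is cut out by a squarefree $P\in V^0$. The number $m_v(P)$ depends only on the place of $K$ below $v$, and outside a fixed finite set it lies in $\log|K^\times|_v$. By Minkowski's theorem for $K$, we may rescale $P$ so that $m_v(P)\le0$ at finite places and $m_v(P)\le T+O(1)$ at infinite places.

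Let $\alpha$ be a weight provided by Proposition \ref{prop:cover}. Then $P$ is a point of length $O(\sqrt D)$ in the lattice
\[
\Lambda_\alpha=\{Q\in V^0:\|Q\|_{v,\alpha}\le1\text{ for all }v\nmid\infty\},
\qquad
|Q|^2=e^{-2T}\sum_{v\mid\infty}\|Q\|_{v,\alpha}^2,
\]
which has rank $n(D+1)$.

Let $\Lambda'\subseteq\Lambda_\alpha$ be a sublattice. Extend the $n$ embeddings of $K$ into $K'$ to automorphisms $\varsigma$ of $K'$. Then $\Lambda'\otimes K'$ injects into the orthogonal sum of the conjugate normed spaces $V^\varsigma$. The injection has norm at most $1$ at finite places and $O(e^T)$ at infinite places. Its image is filtered with quotients embedding in the $V^\varsigma$, and Theorem \ref{thm:slopes} applies to each of these. Therefore
\[
-\log\det\Lambda'\le\big(T+\bar\alpha-(\lambda_f+o(1))\log D\big)\rk\Lambda'+o(D).
\]
Apply Corollary \ref{cor:count}, where $\ell\asymp\log D$, and sum over the weights. With $\cT=T+\log D$, we find
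\[
\log I(D,T)\le n(D+1)\big(T-\lambda_f\log D+o(\cT)\big)^++o(D)+O(M\log\cT).
\]
The last term is $o(D)$ if $T\le\log^2D$, and $o(DT)$ otherwise. This proves \eqref{eq:upper}.

\smallskip\noindent\textit{Step 3---The upper bounds.}
By \eqref{eq:upper} for large degrees, and Schanuel's theorem for the finitely many others,
\begin{equation}\label{eq:crude}
\log I(D',T')\le O\big(D'(T'+1)\big)\qquad(D'\ge1,\ T'\ge0).
\end{equation}
Call a degree $D'\le D$ \emph{small} if $D'\le D/\log^2D$, and \emph{large} otherwise. Fix $0<\delta<\lambda_f/2$. For large $D'$ we have $\log D'\sim\log D$, so \eqref{eq:upper} eventually gives
\begin{equation}\label{eq:large}
\log I(D',T')\le nD'\big((1+\delta)T'-(\lambda_f-2\delta)\log D\big)^++\delta D' .
\end{equation}
If $T\le(\lambda_f-\varepsilon)\log D$, the small degrees contribute $e^{o(D)}$ points by \eqref{eq:crude}, and the positive part in \eqref{eq:large} vanishes for small $\delta$. This proves (i).

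From now on suppose that
\[
T_*:=T-\lambda_f\log D\ge\varepsilon\log D,
\]
so that $T+\log D\ll_\varepsilon T_*$. The same two estimates give $\log\Num_f(D,X)\le(1+o(1))nDT_*$.

\smallskip\noindent\textit{Step 4---Producing divisors.}
Return to $K$ and the original coordinates. Let $r=\lfloor D/M\rfloor\le b$, so that $rM\sim D$. Equip forms with $\|\cdot\|_{\sup}$ at finite places and $\|\cdot\|_2$ at infinite places, and define degrees as in Section \ref{sec:slopes}. By \eqref{eq:lambda} and Proposition \ref{prop:arch},
\[
\deg V_{M-1}\ge\big(\tfrac12-\lambda_f+o(1)\big)M\log D .
\]
By \eqref{eq:mult}, $V_{rM-1}$ is the direct sum of the $r$ spaces $A^iB^{r-1-i}V_{M-1}$. The supremum norms of $A$ and $B$ are $O(1)$, and at most $1$ outside $S$. Hadamard's inequality gives
\[
\deg V_{rM-1}\ge r\deg V_{M-1}-O(r^2M)\ge\big(\tfrac12-\lambda_f+o(1)\big)rM\log D .
\]
The forms in $V_{rM-1}$ of norm at most $1$ at all finite places make up a lattice of rank $nrM$ and logarithmic covolume $-n\deg V_{rM-1}+O(D)$. The body defined by $\|P\|_2\le e^T$ at all infinite places has logarithmic volume $nrM(T-\frac12\log D)+O(D)$. By van der Corput's form of Minkowski's theorem, it contains at least $\exp((1+o(1))nDT_*)$ nonzero lattice points.

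Each such $P$ has $m(P)\le T$, by Jensen's inequality. Since $m(P)\ge0$, the scalars $a$ for which $aP$ is another such point lie in an adelic box of volume $O(e^{nT})$. So there are $O(e^{nT})$ of them. We conclude that at least $\exp((1+o(1))nDT_*)$ effective divisors have degree at most $D$ and height at most $T$.

\smallskip\noindent\textit{Step 5---Extracting points.}
Fix $0<\theta<1$. We claim that at most
\begin{equation}\label{eq:smoothdiv}
\exp\big((\theta+o(1))nDT_*\big)
\end{equation}
effective divisors of degree at most $D$ and height at most $T$ have all their irreducible components of degree at most $\theta D$.

List the components with multiplicity, and let $D_i$ and $h_i$ be their degrees and heights. There are $e^{O(D+T)}$ possibilities for the list of pairs $(D_i,\lceil h_i\rceil)$, and each is shared by at most $\prod_iI(D_i,h_i+1)$ divisors. By \eqref{eq:crude}, the small $D_i$ contribute at most $O(D+DT/\log^2D)$ to the logarithm of this product. For the large $D_i$ we use \eqref{eq:large}, together with $\sum h_i\le T$ and the inequality $\sum(a_i-c)^+\le(\sum a_i-c)^+$ for $a_i,c\ge0$. They contribute at most
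\[
n\theta D\big((1+\delta)T-(\lambda_f-2\delta)\log D\big)+O(D).
\]
As $\delta$ is arbitrary, \eqref{eq:smoothdiv} follows.

By \eqref{eq:smoothdiv} with $1-\theta$ in place of $\theta$, almost all the divisors from Step 4 have a component of degree greater than $(1-\theta)D$. There are at most $\Num_f(D,X)$ choices for this component. What remains has degree less than $\theta D$, so the number of choices for it is bounded by \eqref{eq:smoothdiv}. Hence
\[
\log\Num_f(D,X)\ge(1-\theta+o(1))\,nDT_* .
\]
Letting $\theta\to0$ completes the proof of (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baker} M. Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem{BR} M. Baker and R. Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr. \textbf{159}, Amer. Math. Soc., 2010.

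\bibitem{CS} G. S. Call and J. H. Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. \textbf{89} (1993), 163--205.

\bibitem{Chen} H. Chen, \emph{Convergence des polygones de Harder--Narasimhan}, M\'em. Soc. Math. Fr. \textbf{120} (2010).

\bibitem{CM} H. Chen and A. Moriwaki, \emph{Arakelov geometry over adelic curves}, Lecture Notes in Math. \textbf{2258}, Springer, 2020.

\bibitem{CV} S.-J. Chern and J. D. Vaaler, \emph{The distribution of values of Mahler's measure}, J. Reine Angew. Math. \textbf{540} (2001), 1--47.

\bibitem{DeMarco} L. DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. \textbf{326} (2003), 43--73.

\bibitem{Dub} A. Dubickas, \emph{Polynomials with integral Mahler measures}, New York J. Math. \textbf{30} (2024), 828--843.

\bibitem{DK} A. Dubickas and S. V. Konyagin, \emph{On the number of polynomials of bounded measure}, Acta Arith. \textbf{86} (1998), 325--342.

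\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

\bibitem{HS} P. Habegger and H. Schmidt, \emph{Dynamical canonical heights and finite trees}, arXiv:2608.00774.

\bibitem{Ingram} P. Ingram, \emph{The critical height is a moduli height}, Duke Math. J. \textbf{167} (2018), 1311--1346.

\bibitem{MV} D. Masser and J. D. Vaaler, \emph{Counting algebraic numbers with large height II}, Trans. Amer. Math. Soc. \textbf{359} (2007), 427--445.

\bibitem{Mello} J. Mello, \emph{Dobrowolski-type lower bounds for canonical heights of polynomials of Frobenius type}, arXiv:2611.32713.

\bibitem{Mor} A. Moriwaki, \emph{Arithmetic height functions over finitely generated fields}, Invent. Math. \textbf{140} (2000), 101--142.

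\bibitem{Ol} M. Olechnowicz, \emph{Heights and morphisms in number fields}, arXiv preprint, November 2024.

\bibitem{RS} O. Regev and N. Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. (2) \textbf{199} (2024), 1--49.

\bibitem{Sil} J. H. Silverman, \emph{The arithmetic of dynamical systems}, Grad. Texts in Math. \textbf{241}, Springer, 2007.

\bibitem{Zdunik} A. Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. \textbf{99} (1990), 627--649.

\end{thebibliography}

\end{document}
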